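\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{teor}{Theorem}[section]
\newtheorem{lemma}[teor]{Lemma}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{The Brill--Noether bound for semistable bundles\\ on a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove the non-existence half of the Brill--Noether theorem for
vector bundles of any rank, up to a constant that depends only on the rank:
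if $C$ is a general curve of genus $g$, then every semistable bundle $E$ of
rank $r$ on $C$ satisfies
\[
h^0(E)\,h^1(E)\leq B_r\, g .
\]
The order of magnitude is optimal. In slope $g-1$ this allows $O(\sqrt g)$
sections, whereas the known bounds are linear in $g$.

As an application we show that bundles of bounded rank, inserted in the
eigenvalue estimate of Arezzo, Ghigi and Loi, cannot improve the leading term
of the Yang--Yau inequality.
\end{abstract}

\section{Introduction and statements of the results}

A Riemann surface carrying a vector bundle of small degree with many sections
cannot have a large spectral gap. Let $C$ be a smooth complex projective curve
of genus $g\geq 2$, and let $E$ be a globally generated bundle of rank
$r<h^0(E)$ whose Gieseker point $\Lambda^rH^0(E)\to H^0(\det E)$ is stable under
$\SL(H^0(E))$. Arezzo, Ghigi and Loi \cite{AGL} proved that the first
eigenvalue of any conformal metric on $C$ satisfies
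\begin{equation}\label{agl}
\lambda_1\cdot\operatorname{Area}\leq 4\pi\,\gamma(E),\qquad
\gamma(E)=\frac{h^0(E)\,\deg E}{r\,(h^0(E)-r)} .
\end{equation}
A pencil of minimal degree gives the Yang--Yau bound
$8\pi\lfloor (g+3)/2\rfloor$ \cite{YY}. The last section of \cite{AGL} asks
whether bundles of higher rank can do better, and traces the difficulty to the
Brill--Noether problem in higher rank: how many sections can a semistable
bundle of given rank and degree have on a general curve? In this paper we
answer this question up to a factor depending only on the rank.

For line bundles the answer is the theorem of Griffiths and Harris \cite{GH}:
on a general curve $h^0(L)h^1(L)\leq g$ for every $L$. In rank $r$ the same count
of parameters suggests $h^0(E)h^1(E)\leq r^2(g-1)+1$ for stable $E$. This
inequality has counterexamples (see \cite{BeF} and the survey \cite{Ne}), and
the upper bounds that have been proved are of a much larger order. Let $E$ be
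semistable of slope $\mu=\deg E/r$, with $0\leq\mu\leq g-1$. Clifford's theorem
\cite{BGN} gives $h^0(E)\leq r(1+\mu/2)$. In rank two, Bakker and Farkas
\cite{BF} proved Mercat's conjecture for the general curve, namely
$h^0(E)\leq \mu+2-\lfloor (g-1)/2\rfloor$ whenever $h^0(E)\geq4$. In any rank,
Feyzbakhsh and Li \cite{FL} obtained
\[
h^0(E)<r\Bigl(1+\frac{g\,\mu^2}{4(g-1)^2}+\frac1g\Bigr)
\]
by working on a K3 surface. For $\mu=g-1$ all these bounds are linear in $g$,
while the count of parameters predicts about $r\sqrt g$. As far as we know, a
bound of the predicted order was available in higher rank only for bundles of
rank two with canonical determinant, by a theorem of Teixidor i Bigas
\cite{Te2}. Our main result gives it in all ranks and degrees.

\begin{teor}\label{main}
For every $r\geq1$ there is a constant $B_r$ with the following property. If $C$
is a general curve of genus $g\geq2$, then every semistable vector bundle $E$ on
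$C$ of rank at most $r$ satisfies
\begin{equation}\label{mainest}
h^0(E)\,h^1(E)\leq B_r\,g .
\end{equation}
In particular $h^0(E)\leq\sqrt{B_r\,g}$ if $\mu(E)\leq g-1$.
\end{teor}

Here \emph{general} means outside a proper closed subset of the moduli space,
which may depend on $r$. \emph{Very general} will mean outside countably many
such subsets. There is no restriction on the genus, the degree or the number of
sections.

The estimate is optimal, up to the constant, at every integer slope
$0\leq\mu\leq 2g-2$. Indeed, the classical existence theorem \cite{ACGH} provides a
line bundle $L$ of degree $\mu$ with $h^0(L)h^1(L)>g/4$, and one takes
$E=L^{\oplus r}$. It is not enough to assume that $C$ is general with respect to
line bundles. Hyperplane sections of a general K3 surface have this property
\cite{Laz}, and yet they carry semistable bundles of rank two and slope $g-1$
with about $g/2$ sections \cite{Vo,BF}.

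Theorem \ref{main} also gives information on unstable bundles and on coverings.

\begin{teor}\label{cons}
Let $C$ be a general curve of genus $g\geq 2$ and let $E$ be any vector bundle on
$C$ of rank at most $r$.
\begin{enumerate}
\item $h^0(E)\leq\max_F\chi(F)+r\sqrt{B_rg}$, where $F$ runs over the subbundles
of $E$, including $0$ and $E$.
\item If every nonzero quotient bundle of $E$ has slope greater than
$g-1+r\sqrt{B_rg}$, then $E$ is generically generated by its global sections.
\item If $C'\to C$ is a connected unramified covering of degree at most $r$, then
$h^0(L)h^1(L)\leq B_rg$ for every line bundle $L$ on $C'$.
\end{enumerate}
\end{teor}

Returning to the question of \cite{AGL}, we find that in bounded rank pencils
are asymptotically the best choice in \eqref{agl}.

\begin{teor}\label{eigen}
For every $r\geq1$ and $\eps>0$ there is $g_0$ with the following property. On a
very general curve of genus $g\geq g_0$, every globally generated bundle $E$ with
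$\rk E\leq r$, $h^0(E)>\rk E$ and stable Gieseker point satisfies
$\gamma(E)\geq(1-\eps)g$.
\end{teor}

The proof of Theorem \ref{main} starts, as in \cite{GH}, from a rational curve
with $g$ generic nodes. We then move the nodes one at a time into a marked point
$o$, in the spirit of limit linear series \cite{EH,Te1}. Twisting a sheaf by
multiples of $o-\infty$ moves it along a geometric progression in the Jacobian,
and many sections force its theta function to have many zeros on this
progression. In rank one the theta function degenerates to a product of at most
$g$ linear factors, each of which accounts for at most one zero. In higher rank
it does not factor, and it may even vanish identically \cite{Ra}.

Three facts take the place of the factorization. First, as the gluing at the
nodes is rescaled, the conditions that the nodes leave at $o$ move in a
Grassmannian whose size is bounded in terms of $r$ (Lemma \ref{core}). Their
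Pl\"ucker vector, which replaces the theta function, is therefore a product of
matrices of bounded size, each depending on one variable. Second, such a product
has only $O(g)$ zeros on a generic geometric progression (Theorem \ref{zero}).
Third, if semistability is lost at some stage, one can stop there and conclude
by induction on the rank.

The matrix products just mentioned are known in complexity theory as read-once
oblivious algebraic branching programs. The description of their width by
coefficient spaces goes back to Nisan \cite{Ni}, and leading terms of coefficient
spaces are used in \cite{AGKS} to find points where they do not vanish; see also
\cite{GKS} for bounded width. We have not found the linear bound of Theorem
\ref{zero} in that literature. The size of $B_r$, and a second question of
\cite{AGL}, are discussed in the last section.

\section{The set up and the proofs}

All fields have characteristic zero.

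\subsection{Width and leading coefficients}\label{leading}

Let $L$ be a field with a real valuation $v$, and suppose that $v$ is trivial on a
subfield $L'$ which maps isomorphically onto the residue field. The valuation of
a vector in $L^n$, or of a polynomial, is the smallest valuation of its
coefficients. If $v(h)\geq0$ we write $\bar h$ for the reduction of $h$. The
\emph{reduction} of a subspace $Y\subset L^n$ is
$\overline Y=\{\bar h:h\in Y,\ v(h)\geq0\}$. By a \emph{Pl\"ucker vector} of $Y$ we
mean a generator of its top exterior power. Putting a basis of $Y$ in echelon
form with respect to a Pl\"ucker coordinate of smallest valuation, one sees that
$\dim\overline Y=\dim Y$, and that a Pl\"ucker vector of $Y$ of valuation zero
reduces to a Pl\"ucker vector of $\overline Y$.

Let $U$ be a finite dimensional space of polynomials in $t_1,\dots,t_n$. For
$0\leq j\leq n$, expand the elements of $U$ in the variables $t_{j+1},\dots,t_n$, and
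let $U_{(j)}$ be the span of all the coefficients. It is a space of polynomials in
$t_1,\dots,t_j$, and $U_{(n)}=U$. The \emph{width} of $U$ is $\max_j\dim U_{(j)}$, and
the width of a polynomial is the width of the line it spans. The width does not
increase on passing to a subspace, to $U_{(j)}$, or to $\overline U$. For the last
operation this follows from
\begin{equation}\label{widthred}
(\overline U)_{(j)}\subset\overline{U_{(j)}} .
\end{equation}

Fix positive integers $r,w,i$. Let $P\subset L[t_1,\dots,t_i]$ and
$P'\subset L'[t_1,\dots,t_{i-1}]$ be the spaces of polynomials of degree at most $r$
in each variable. For $0\neq h=\sum_mh_mt_i^m\in P$ and $x\in\R$ put
\[
v_x(h)=\min_m\,\bigl(v(h_m)+mx\bigr).
\]
A degree $m$ is \emph{dominant} at $x$ if it attains the minimum, and $x$ is a
\emph{corner} of $h$ if at least two degrees are dominant. We denote by
$\ell_x(h)\subset P'$ the reduction of the line $Lh_m$, where $m$ is the smallest
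dominant degree. Note that $\ell_x(h)=\ell_{x+\eps}(h)$ for all small $\eps>0$.

The space $\Lambda^dP$ is also graded by the degree in $t_i$, which now runs from
$0$ to $rd$. We define the corners of a $d$-dimensional subspace of $P$ to be those
of its Pl\"ucker vector. There are at most $rd$ of them.

An \emph{arrangement} is a nonempty finite union $Z$ of nonzero subspaces, whose
irreducible components have dimensions adding up to at most $w$. The corners of
$Z$ are those of its components. We set
\[
\ell_xZ=\bigcup_{0\neq h\in Z}\ell_x(h),\qquad
\nu(Z)=\sum_{Y\text{ component of }Z}(w+1)^{\dim Y}.
\]
Thus $\nu(Z)$ is a positive integer, at most $H:=(w+1)^w$.

\begin{lemma}\label{arr}
Let $Z\subset Z'$ be arrangements in $P$.
\begin{enumerate}
\item If $Z\neq Z'$, then $\nu(Z)<\nu(Z')$.
\item $Z$ has at most $rw$ corners. For every $x$ the set $\ell_xZ$ is an arrangement
in $P'$ with $\nu(\ell_xZ)\leq\nu(Z)$. It is independent of $x$ on any open interval
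containing no corner of $Z$.
\item If an open interval $I$ contains no corner of $Z'$, and
$\nu(\ell_xZ')=\nu(Z')$ for $x\in I$, then $I$ contains no corner of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
To prove (1), discard the components common to $Z$ and $Z'$. Some component of
$Z'$ remains; let $d$ be the largest dimension of such a component. Each remaining
component of $Z$ is properly contained in a remaining component of $Z'$. There are
at most $w$ of them, so they contribute at most $w(w+1)^{d-1}<(w+1)^d$ to $\nu(Z)$.

Now let $Y\subset P$ be a subspace of dimension $1\leq d\leq w$, and let $I$ be an
open interval containing no corner of $Y$. Write $\deg$ for the degree in $t_i$. The
Pl\"ucker vector of $Y$ has a single dominant degree on $I$. Among the Pl\"ucker
coordinates of that degree choose one of smallest valuation. It is indexed by a
set $S$ of $d$ monomials, and $Y$ has a basis
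\[
y_s=s+\sum_{e\notin S}c_{se}\,e\qquad(s\in S),
\]
where $e$ runs over the other monomials. Up to sign, $c_{se}$ is the coordinate
indexed by $(S\setminus\{s\})\cup\{e\}$ divided by the chosen one. Hence for $x\in I$
\begin{equation}\label{echelon}
v(c_{se})+x\deg e\geq x\deg s,\quad\text{strictly if }\deg e\neq\deg s .
\end{equation}
Let $y'_s\in P'$ be the reduction of the coefficient of $t_i^{\deg s}$ in $y_s$. The
$y'_s$ with $\deg s=m$ form a basis of a subspace $Y_m$, and $\sum_m\dim Y_m=d$.

If $h=\sum b_sy_s\neq0$ and $x\in I$, then \eqref{echelon} shows that
$v_x(h)=\min_s(v(b_s)+x\deg s)$, and that for each dominant $m$ the line $Lh_m$
reduces to a line in $Y_m$. Conversely, every line in $Y_m$ equals $\ell_x(h)$ for all
$x\in I$, where $h$ is a suitable $L'$-linear combination of the $y_s$ with
$\deg s=m$. Therefore $\ell_xY=\bigcup_mY_m$ for $x\in I$. Since each $\ell_x(h)$ is
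right continuous, the same holds at the left endpoint of $I$. This describes
$\ell_xY$ for every real $x$. Moreover
\[
\sum_{Y_m\neq0}(w+1)^{\dim Y_m}\leq(w+1)^d,
\]
with equality only if all $s\in S$ have the same degree. This proves (2).

Suppose that all $s\in S$ have degree $m$. A subspace of $Y$ of dimension $d'$ has a
basis whose coordinate vectors with respect to the $y_s$ have valuation zero and
independent reductions. By \eqref{echelon}, $md'$ is the only dominant degree of
its Pl\"ucker vector on $I$, so it has no corner in $I$. Under the hypothesis of (3)
this applies to every component $Y$ of $Z'$, and each component of $Z$ lies in one
of them.
\end{proof}

\subsection{A zero estimate}

For $\tau=(\tau_1,\dots,\tau_n)$ and $a\in\Z$ we write
$\tau^a=(\tau_1^a,\dots,\tau_n^a)$, and $\mult_{\tau^a}f$ for the order of vanishing
of a polynomial $f$ at this point.

\begin{teor}\label{zero}
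For all $r,w\geq1$ there is a constant $c(r,w)$ with the following property. Let $K$
be an algebraically closed field and let $\tau_1,\dots,\tau_n\in K$ be algebraically
independent over $\Q$. If $0\neq f\in K[t_1,\dots,t_n]$ has degree at most $r$ in each
variable and width at most $w$, then
\[
\sum_{a\in\Z}\mult_{\tau^a}f\leq c(r,w)\,n .
\]
\end{teor}

\begin{proof}
Choose algebraically closed fields $L_0\subset\dots\subset L_n=K$ such that $\tau_i$ is
transcendental over $L_{i-1}$ and $L_i$ is the algebraic closure of $L_{i-1}(\tau_i)$.
Give $L_i$ a valuation which is trivial on $L_{i-1}$ and has $v(\tau_i)=1$. Its residue
field is $L_{i-1}$. Let $P_i\subset L_i[t_1,\dots,t_i]$ be the space of polynomials of
degree at most $r$ in each variable. The operations $\ell_x$ then lead from $P_i$ to
$P_{i-1}$.

Put $U_n=Kf$, and let $U_{i-1}\subset P_{i-1}$ be the reduction of $(U_i)_{(i-1)}$. These
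spaces are nonzero and have width at most $w$, so they are arrangements, and
$\ell_xU_i\subset U_{i-1}$. For $i\leq j$ let $Z^i_j(x)\subset P_i$ be the arrangement
obtained from $U_j$ by applying $\ell_x$ exactly $j-i$ times. Then
\begin{equation}\label{chain}
U_i=Z^i_i(x)\supset Z^i_{i+1}(x)\supset\dots\supset Z^i_n(x),
\end{equation}
and the last term is a line. A pair $(x,i)$, with $x\in\R$ and $1\leq i\leq n$, is called
\emph{active} if $x$ is a corner of some term of \eqref{chain}.

\medskip\noindent
\emph{Step 1. The sum to be estimated is at most $r$ times the number of active
pairs.}
Let $a\in\Z$, let $h$ span $Z^i_n(a)$, and let $e$ be the multiplicity of $h$ at
$(\tau_1^a,\dots,\tau_i^a)$. Rescale $h(t_1,\dots,t_{i-1},\tau_i^at_i)$ so that it has
valuation zero, and reduce it. The result $\sum_mh'_mt_i^m$ has multiplicity at least
$e$ at $(\tau_1^a,\dots,\tau_{i-1}^a,1)$. The coefficient $h'_m$ is nonzero exactly when $m$
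is dominant for $h$ at $a$, and the first nonzero one spans $Z_n^{i-1}(a)$.

If $a$ is not a corner of $h$, there is only one nonzero $h'_m$, and it has
multiplicity at least $e$ at $(\tau_1^a,\dots,\tau_{i-1}^a)$. In general, expanding in
powers of $t_i-1$ shows that every $h'_m$ has multiplicity at least $e-r$ there. Since
$Z_n^0(a)$ is spanned by a nonzero constant, $\mult_{\tau^a}f$ is at most $r$ times the
number of active pairs of the form $(a,i)$.

\medskip\noindent
\emph{Step 2. Counting the active pairs.}
The \emph{index} of an active pair $(x,i)$ is the smallest $j\geq i$ such that $x$ is a
corner of $Z^i_j(x)$, and its \emph{size} is $\nu(Z^i_j(x))$ for this $j$. Let $e_s$ be the
number of active pairs of size at least $s$. Then $e_{H+1}=0$, and we will show that
for $1\leq s\leq H$
\begin{equation}\label{rec}
e_s\leq rwn+H(rw+1)^H\bigl((rw+1)n+He_{s+1}\bigr).
\end{equation}
By descending induction on $s$, this bounds $e_1$ by a multiple of $n$ depending only
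on $r$ and $w$, and proves the theorem.

Fix $s$, and assume that $e_{s+1}$ is finite. An active pair $(x,i)$ of index $i$ comes
from a corner of $U_i$, so there are at most $rwn$ of these. For $1\leq i<j\leq n$, say
that $(x,i)$ is \emph{$j$-live} if
\[
Z^i_j(x)\neq Z^i_{j-1}(x)\quad\text{and}\quad\nu(Z^i_j(x))\geq s .
\]
Say that it is \emph{$j$-critical} if, in addition, $x$ is a corner of $Z^i_j(x)$ but not
of $Z^i_{j-1}(x)$. An active pair of size at least $s$ and index $j>i$ is $j$-critical.
We record three consequences of Lemma \ref{arr}.
\begin{enumerate}
\item[(a)] If $(x,i)$ is not $j$-live, then neither is $(x,i')$ for $i'<i$. This follows
from part (2).
\item[(b)] A given pair is $j$-live for at most $H$ values of $j$. This follows from
part (1) and \eqref{chain}.
\item[(c)] Given $j$ and $x$, at most $H$ pairs $(x,i)$ are $j$-critical. Indeed, by parts
(2) and (3), $\nu(Z^i_{j-1}(x))$ never increases when $i$ is lowered by one, and it
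drops whenever $(x,i)$ is $j$-critical.
\end{enumerate}

Call $x$ \emph{$j$-marked} if it is a corner of $U_j$, or if for some $i$ the pair $(x,i)$
is $j$-live and $x$ is a corner of $Z^i_{j-1}(x)$. In the second case $(x,i)$ is active
of index at most $j-1$, so its size is at least
$\nu(Z^i_{j-1}(x))>\nu(Z^i_j(x))\geq s$. By (b), the numbers $m_j$ of $j$-marked points
satisfy
\begin{equation}\label{marks}
\sum_jm_j\leq rwn+He_{s+1}.
\end{equation}

\emph{Claim.} Let $0\leq i<j$ and let $I$ be an open interval without $j$-marked points.
Suppose that $Z=Z^i_j(x)$ and $Z'=Z^i_{j-1}(x)$ are independent of $x\in I$, and that
$\nu(Z')\leq b$. Then at most $(rw+1)^b-1$ points $x\in I$ occur in a $j$-critical pair
$(x,i')$ with $i'\leq i$.

We argue by induction on $i$, the case $i=0$ being empty. By (a) we may assume that
the pairs $(x,i)$, $x\in I$, are $j$-live. Since $I$ has no marked point, it contains no
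corner of $Z'$, and so $\ell_xZ'$ is constant on $I$. If $\nu(\ell_xZ')=\nu(Z')$, then $I$
contains no corner of $Z$ either. In this case no pair $(x,i)$ with $x\in I$ is
$j$-critical, $\ell_xZ$ is constant on $I$, and the induction hypothesis applies with the
same $b$. If $\nu(\ell_xZ')<\nu(Z')$, the corners of $Z$ cut $I$ into at most $rw+1$ open
intervals. On each of them the induction hypothesis applies with $b-1$. The number
of points is then at most
\[
rw+(rw+1)\bigl((rw+1)^{b-1}-1\bigr)=(rw+1)^b-1 .
\]
This proves the claim.

The $j$-marked points cut $\R$ into $m_j+1$ open intervals. On each of them
$Z^{j-1}_j(x)=\ell_xU_j$ and $Z^{j-1}_{j-1}(x)=U_{j-1}$ are constant, so the claim applies
with $i=j-1$ and $b=H$. Hence at most $(m_j+1)(rw+1)^H$ real numbers occur in
$j$-critical pairs. Together with (c) and \eqref{marks}, this gives \eqref{rec}.
\end{proof}

\subsection{Sheaves on rational nodal curves}\label{nodalsec}

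For a nonzero torsion free sheaf $F$ on an integral projective curve put
$\sigma(F)=\chi(F)/\rk F$. On a smooth curve of genus $g$ this is $\mu(F)+1-g$. Let
$\sigma_{\max}(F)$ be the maximum of $\sigma$ over the nonzero subsheaves of $F$. The
sheaf $F$ is \emph{semistable} if $\sigma_{\max}(F)=\sigma(F)$. Otherwise its
Harder--Narasimhan factors are semistable torsion free sheaves of smaller rank, with
$\sigma\leq\sigma_{\max}(F)$.

We will use Langton's theorem \cite{La} in the form given in
\cite[Theorem 2.B.1]{HL}. Let $X$ be an integral projective curve over an
algebraically closed field, and let $R$ be a discrete valuation ring containing this
field as its residue field. Then a semistable sheaf on the generic fibre of $X_R$
extends to an $R$-flat coherent sheaf whose special fibre is torsion free and
semistable.

Let $K$ be an algebraically closed field. A \emph{generic nodal curve} of genus
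$g\geq0$ is obtained from $\PP^1_K$ by identifying $p_j$ with $q_j$ for $j=1,\dots,g$,
where $p_1,q_1,\dots,p_g,q_g\in K$ are algebraically independent over $\Q$. Its partial
normalizations are again generic nodal curves. Theorem \ref{main} will be deduced
from the following statement.

\begin{teor}\label{nodal}
For every $r\geq1$ there is a constant $A_r$ such that, on a generic nodal curve of
genus $g$, every semistable sheaf $E$ with $\rk E\leq r$ and $\sigma(E)<0$ satisfies
$h^0(E)\leq A_r\,g/|\sigma(E)|$.
\end{teor}

For the rest of this subsection we fix a generic nodal curve $X_0$ of genus $g$ and a
semistable sheaf $E_0$ of rank $r$ on it. Let $z$ be the coordinate of $\PP^1$, let $o$ be
the point $z=0$, and put
\[
k=h^0(E_0),\qquad\tau_j=q_j/p_j,\qquad w=2^{r(r-1)} .
\]
Choose algebraically closed fields $K=K_0\supset K_1\supset\dots\supset K_g$ such that
$K_g$ contains all the $\tau_j$, the element $p_i$ is transcendental over $K_i$, and
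$K_{i-1}$ is the algebraic closure of $K_i(p_i)$. Let $X_i$ be the curve in which only the
pairs $p_j,q_j$ with $j>i$ are identified. It is defined over $K_i$. Define subsets
$\Sigma_i\subset(K_g^*)^i$ by letting $\Sigma_0$ be a point and
\[
\Sigma_i=\{(1,\dots,1,c):c\in K_g^*\}\cup\{(u,\tau_i):u\in\Sigma_{i-1}\}.
\]
The set $\Sigma_i$ contains the identity and generates the group $(K_g^*)^i$.

Let $E$ be a torsion free sheaf on $X_i$. We denote by $J(E)$ the space of $K_i$-linear
forms on the stalk $E_o$ that vanish on $z^mE_o$ for some $m$. The function $z$ acts on it
by $(z\phi)(s)=\phi(zs)$. For $s\in E_o$ we write $\iota_s$ for contraction with $s$ on the
exterior algebra of $J(E)$. The \emph{coordinates} of an element of
$\Lambda^\bullet J(E)\otimes K_i[t]$ are taken in a basis of $\Lambda^\bullet J(E)$; their
span does not depend on the basis.

A \emph{system of level $i$} consists of a torsion free sheaf $E$ of rank $r$ on $X_i$ over
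$K_i$, a subspace $V\subset H^0(E)$ of dimension $k$, a subspace
$N=N(t)\subset J(E)\otimes K_i(t)$, where $t=(t_1,\dots,t_i)$, and a Pl\"ucker vector
$\theta$ of $N$, subject to the following conditions.
\begin{enumerate}
\item[(S1)] $\dim N=\chi(E)-\chi(E_0)$, and the coordinates of $\theta$ are polynomials of
degree at most $r$ in each variable.
\item[(S2)] $zN(ut)\subset N(t)$ for all $u\in\Sigma_i$, where $ut=(u_1t_1,\dots,u_it_i)$.
\item[(S3)] For all integers $a\geq0$, $j\geq1$ and all $s_1,\dots,s_j\in V$, the coordinates of
$\iota_{z^as_1}\cdots\iota_{z^as_j}\theta$ vanish to order at least $j$ at
$t=(\tau_1^a,\dots,\tau_i^a)$.
\end{enumerate}
The space $N(t)$ records the conditions left at $o$ by the first $i$ nodes, when the gluing
at the $j$-th node has been multiplied by $t_j$.

Let $N^c=N\cap J(E)$ be the space of constant forms in $N$. By (S2) it is stable under $z$.
Its common kernel is therefore a subsheaf $E^c\subset E$, equal to $E$ away from $o$. We
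call it the \emph{core} of the system.

\begin{lemma}\label{core}
For any system, $\chi(E^c)\leq\chi(E_0)+r(r-1)$, and the coordinates of $\theta$ span a
$K_i$-vector space of dimension at most $w$.
\end{lemma}

\begin{proof}
Put $\Gamma=E^c_o\otimes K_i(t)$, and let $W=W(t)\subset\Gamma$ be the common kernel of the
forms in $N(t)$. It contains $z^m\Gamma$ for large $m$, and $N$ is its annihilator. By (S2),
$zW(t)\subset W(ut)$ for $u\in\Sigma_i$. For $n\geq0$ let $F_n(t)$ be the image of
$W\cap z^n\Gamma$ in
\[
z^n\Gamma/z^{n+1}\Gamma\cong(E^c_o/zE^c_o)\otimes K_i(t).
\]
Then $F_n(t)\subset F_{n+1}(ut)$ for all $u\in\Sigma_i$. In particular
$F_0\subset F_1\subset\cdots$.

The space $F_0$ lies in no hyperplane defined over $K_i$. Otherwise an equation of this
hyperplane would extend to a form in $J(E)$ which vanishes on $W$ but not on $E^c_o$,
against the definition of $E^c$. In particular $F_0\neq0$.

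Suppose that $\dim F_n=\dim F_{n+1}$. Then $F_{n+1}(ut)=F_n(t)=F_{n+1}(t)$ for all
$u\in\Sigma_i$, so $F_{n+1}(t)$ is invariant under the whole group $(K_g^*)^i$. A rational
function invariant under this group is constant, hence $F_{n+1}$ is defined over $K_i$.
Since it contains $F_0$, it has dimension $r$.

Thus $\dim F_n$ increases strictly until it reaches $r$, and $\dim F_n=r$ for $n\geq r-1$.
It follows that
\[
z^{r-1}\Gamma\subset W\subset\Gamma .
\]
So $N$ lies between two spaces defined over $K_i$, namely $N^c$ and the annihilator of
$z^{r-1}E^c_o$, whose dimensions differ by $r(r-1)$. Therefore $\theta$ takes its values in a
fixed space of dimension at most $2^{r(r-1)}$, and
\[
\chi(E^c)=\chi(E_0)+\dim N-\dim N^c\leq\chi(E_0)+r(r-1).\qedhere
\]
\end{proof}

We call a system \emph{good} if the span of the coordinates of $\theta$ has width at most $w$
and $\sigma_{\max}(E^c)\leq\sigma(E_0)+r$. Taking $E=E_0$, $V=H^0(E_0)$, $N=0$ and $\theta=1$ we
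get a good system of level $0$.

\begin{lemma}\label{step}
Let $1\leq i\leq g$ and let $(E,V,N,\theta)$ be a good system of level $i-1$. Let
$\pi:X_i\otimes K_{i-1}\to X_{i-1}$ be the normalization of the $i$-th node, and put
$G=\pi^*E^c/\text{torsion}$. Then $\sigma_{\max}(G)\leq\sigma(E_0)+r+2$. If $G$ is semistable,
there is a good system of level $i$.
\end{lemma}

\begin{proof}
Write $p=p_i$, $q=q_i=\tau_ip$, $t'=(t_1,\dots,t_{i-1})$ and $t=(t',t_i)$.

\medskip\noindent
\emph{The equations of the node.}
The ideal of the node is $\pi_*\OO(-p-q)$, and $E^c$ generates $G$. Hence
\[
\pi_*(G(-p-q))\subset E^c\subset\pi_*G .
\]
The first inclusion gives $\sigma_{\max}(G)-2\leq\sigma_{\max}(E^c)$, which is the first
assertion. The image of $E^c$ in the sum of fibres $G|_p\oplus G|_q$ surjects onto both
summands. So $E^c$ is defined in $\pi_*G$ by $b\leq r$ equations
\[
\alpha_l(s)=\beta_l(s),\qquad l=1,\dots,b,
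\]
where the $\alpha_l$ are independent linear forms on $G|_p$ and the $\beta_l$ are independent
linear forms on $G|_q$. By Lemma \ref{core},
\begin{equation}\label{chiG}
\chi(G)=\chi(E^c)+b\leq\chi(E_0)+r^2 .
\end{equation}

For large $M$ we have $E\subset E^c(Mo)$, and we may assume that equality holds. Indeed,
replace $E$ by $E^c(Mo)$ and $N$ by its preimage under the restriction map
$J(E^c(Mo))\to J(E)$. Replace $\theta$ by $\kappa\wedge\tilde\theta$, where $\kappa$ is a constant
Pl\"ucker vector of the kernel of this map and $\tilde\theta$ is the lift of $\theta$ by a constant
linear section. The forms in the kernel vanish on all $z^as$ with $s\in V$ and $a\geq0$. So
(S1)--(S3) are preserved, and so are the core and the span of the coordinates of $\theta$.

Thus $V\subset H^0(G(Mo))$. Choose $m\geq M$ such that $N$ vanishes on $z^mE_o$, and let $D$ be
the divisor $z^m(z-p)(z-q)=0$. We regard the elements of $N$, the $\alpha_l$ and the $\beta_l$ as
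linear forms on $H^0(G(Mo)|_D)$, and put
\begin{gather*}
N^+(t)=N(t')\oplus\langle t_i\alpha_1-\beta_1,\dots,t_i\alpha_b-\beta_b\rangle,\\
\theta^+=\theta\wedge(t_i\alpha_1-\beta_1)\wedge\dots\wedge(t_i\alpha_b-\beta_b).
\end{gather*}
Then $\dim N^+=\chi(G(Mo))-\chi(E_0)$, and $\theta^+$ is a Pl\"ucker vector of $N^+$ of degree at
most $r$ in each variable. For $s\in V$ we have
\[
(t_i\alpha_l-\beta_l)(z^as)=p^a\,\alpha_l(s)\,(t_i-\tau_i^a).
\]
Since contractions obey the Leibniz rule, $\theta^+$ satisfies (S3) in the variables $t$.

The function $z$ acts on $\alpha_l$ by $p$ and on $\beta_l$ by $\tau_ip$. Hence
\begin{equation}\label{inv1}
zN^+(ut',\tau_it_i)\subset N^+(t)\qquad(u\in\Sigma_{i-1}).
\end{equation}
Given $c\in K_g\setminus\{0,1\}$, put $\xi=(\tau_i-c)/(1-c)\in K_g$, so that $c(1-\xi)=\tau_i-\xi$.
Then $(z-\xi p)(ct_i\alpha_l-\beta_l)=(\tau_i-\xi)\,p\,(t_i\alpha_l-\beta_l)$. As $zN\subset N$, we get
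\begin{equation}\label{inv2}
(z-\xi p)\,N^+(t',ct_i)\subset N^+(t).
\end{equation}

\medskip\noindent
\emph{The limit as $p\to0$.}
Assume now that $G$ is semistable. All our data are defined over a finite extension $L$ of
$K_i(p)$. Let $R\subset L$ be a discrete valuation ring containing $K_i$, with fraction field $L$
and with $p$ in its maximal ideal. Its residue field is $K_i$. By Langton's theorem $G$ extends
to an $R$-flat sheaf $\cG$ on $X_i\otimes R$ with semistable special fibre $\overline G$. Put
$\overline E=\overline G(Mo)$.

The divisor $D$ extends to a subscheme which is finite and flat over $R$, with special fibre
$(m+2)o$. The sheaf $\cG$ is locally free along it, because $\overline G$ is locally free at $o$.
Therefore
\[
\cJ=\Hom_R\bigl(H^0(\cG(Mo)|_D),R\bigr)
\]
is a free $R$-module on which $z$ acts. Its reduction is the space of forms in $J(\overline E)$
that vanish on $z^{m+2}\overline E_o$.

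Extend the valuation to $L(t)$ as in Section \ref{leading}, so that the residue field is
$K_i(t)$. Using a basis of $\cJ$, let $\overline N$ be the reduction of $N^+$. Multiply $\theta^+$ by
an element of $L$ so that it has valuation zero, and let $\bar\theta$ be its reduction. This is a
Pl\"ucker vector of $\overline N$. Finally, $V\cap H^0(\cG(Mo))$ is a saturated submodule of rank $k$
of a free $R$-module, and $H^0(\cG(Mo))\otimes_RK_i$ injects into $H^0(\overline E)$. So this
submodule reduces to a $k$-dimensional subspace $\overline V\subset H^0(\overline E)$.

We check that $(\overline E,\overline V,\overline N,\bar\theta)$ is a system of level $i$. Condition (S1)
holds because $\chi$ is constant in flat families. Condition (S3) passes to the reduction,
because the $\tau_j$ lie in $K_i$ and every element of $\overline V$ lifts to $V\cap H^0(\cG(Mo))$. As for
(S2), the substitutions $t\mapsto ut$ with $u\in(K_g^*)^i$ commute with reduction, and $z-\xi p$
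reduces to $z$. So \eqref{inv1} and \eqref{inv2} give (S2) for every $u\in\Sigma_i$ other than the
identity. If $\phi(t)\in\overline N$ has polynomial coordinates, the equation
$z\phi(t',ct_i)\wedge\bar\theta(t)=0$ is polynomial in $c$ and holds for infinitely many $c$. Hence it
holds for $c=1$, which is the remaining case.

It remains to see that the new system is good. Let $U$ and $U^+$ be the spans of the coordinates
of $\theta$ and $\theta^+$. Then $U^+_{(j)}\subset U_{(j)}$ for $j\leq i-1$. The span $U'$ of the coordinates of
$\bar\theta$ lies in the reduction of $U^+$, so \eqref{widthred} gives $\dim U'_{(j)}\leq w$ for $j\leq i-1$.
For $j=i$ the same bound is given by Lemma \ref{core}.

The forms in $\cJ$ that vanish on $\cG$ make up a direct summand, dual to the free module
$\cG(Mo)/\cG$. Its generic fibre is $N^c\subset N^+$. Hence $\overline N$ contains all forms vanishing on
$\overline G_o$, and the new core is contained in $\overline G$. Since $\overline G$ is semistable,
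\eqref{chiG} shows that the new core has $\sigma_{\max}\leq\sigma(E_0)+r$.
\end{proof}

\subsection{The proofs}

\begin{proof}[Proof of Theorem \ref{nodal}]
We argue by induction on $r$, with $A_0=0$ and
\[
A_r=\max\bigl\{4r(r+2),\ 2c(r,w)+4rA_{r-1}\bigr\},\qquad w=2^{r(r-1)} .
\]
It suffices to treat a sheaf $E_0$ of rank exactly $r$. We keep the notation of Section
\ref{nodalsec} and put $\delta=-\sigma(E_0)>0$.

The sheaf $E_0(-go)$ is semistable with $\sigma<\chi(\OO_{X_0})$, so it has no sections and
$k\leq rg$. This settles the case $\delta\leq4(r+2)$. Assume from now on that $\delta>4(r+2)$.

Start from the good system of level $0$ and apply Lemma \ref{step} as long as possible. We reach a
good system $(E,V,N,\theta)$ of some level $i$, such that either $i=g$, or $i<g$ and the sheaf $G$
obtained from $E^c$ by normalizing the next node is not semistable. If $i=g$ we put $G=E^c$. In both
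cases $\sigma_{\max}(G)\leq-\delta+r+2$.

Let $f$ be a nonzero coordinate of $\theta$. It has width at most $w$. By Theorem \ref{zero} there is
an integer $a$ with $0\leq a\leq\delta/2$ such that
\[
e:=\mult_{(\tau_1^a,\dots,\tau_i^a)}f\leq2c(r,w)\,g/\delta .
\]
Suppose that $s_1,\dots,s_j\in V$ and that $z^as_1,\dots,z^as_j$ are linearly independent in
$E_o/E^c_o$. Choose $\phi_1,\dots,\phi_j\in N^c$ dual to them. Since these forms lie in $N$,
\[
\theta=\pm\,\phi_1\wedge\dots\wedge\phi_j\wedge\iota_{z^as_1}\cdots\iota_{z^as_j}\theta .
\]
They are constant, so (S3) gives $j\leq e$. Therefore the $s\in V$ with $z^as\in E^c_o$ form a subspace
of codimension at most $e$. They are sections of $E^c(ao)$, and so
\[
k-e\leq h^0(G(ao)),\qquad\sigma_{\max}(G(ao))\leq-\delta+r+2+\delta/2\leq-\delta/4 .
\]

If $i=g$ the curve is $\PP^1$, and $h^0(G(ao))=0$. If $i<g$, then $G(ao)$ has at most $r$
Harder--Narasimhan factors. They have rank less than $r$ and $\sigma\leq-\delta/4$, and they live on a
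generic nodal curve of genus less than $g$. By induction $h^0(G(ao))\leq4rA_{r-1}g/\delta$. In both
cases $k\leq A_rg/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $B_r=8rA_r$. Let $X$ be a generic nodal curve of genus $g$ over the complex numbers. We first
prove \eqref{mainest} for a semistable sheaf $E$ on $X$ of rank $s\leq r$ with $\chi=\chi(E)\leq0$. We may
assume that $k=h^0(E)\geq1$, and then $\chi\geq s(1-g)$ by semistability.

If $k<2s$, then $h^1(E)=k-\chi\leq2sg$, and $k\,h^1(E)\leq4r^2g\leq B_rg$. If $k\geq2s$, put
$b=\lfloor k/(2s)\rfloor\geq k/(4s)$. The sheaf $E(-bo)$ has at least $k/2$ sections, and
\[
-\sigma(E(-bo))=b-\frac{\chi}{s}\geq\frac{k-\chi}{4s}=\frac{h^1(E)}{4s}.
\]
Theorem \ref{nodal} gives $k\,h^1(E)\leq8rA_rg$.

Since $X$ is a stable curve, it is a fibre of a flat projective family of integral curves over an
irreducible variety $S$ that dominates the moduli space of curves of genus $g$. Fix $s\leq r$ and
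$s(1-g)\leq\chi\leq0$, and let $k$ be the least positive integer with $k(k-\chi)>B_rg$. By
\cite[Theorem 1.21]{Si}, the semistable sheaves of rank $s$ and Euler characteristic $\chi$ on the
fibres are parametrized by an open subset of a relative Quot scheme, and this open subset has a good
quotient which is projective over $S$. The condition $h^0\geq k$ defines a closed invariant subset of
it. The image of this subset in $S$ is therefore closed, and we have just seen that it misses the
point corresponding to $X$.

There are finitely many pairs $(s,\chi)$ to consider, and semistable sheaves with $\chi<s(1-g)$ have no
sections. So \eqref{mainest} holds on a general curve whenever $\chi(E)\leq0$. The case $\chi(E)>0$
follows by Serre duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cons}]
By Theorem \ref{main}, each Harder--Narasimhan factor $Q$ of $E$ satisfies
\[
h^0(Q)=\max\{\chi(Q),0\}+\min\{h^0(Q),h^1(Q)\}\leq\max\{\chi(Q),0\}+\sqrt{B_rg}.
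\]
The factors with $\chi>0$ make up a subbundle $F$ of $E$. Summing over all factors gives (1).

For (2), let $E'\subset E$ be the subbundle generically generated by $H^0(E)$, and suppose that
$E'\neq E$. For every subbundle $F\subset E'$ the hypothesis gives $\chi(E/F)>r\sqrt{B_rg}$, that is
$\chi(F)+r\sqrt{B_rg}<\chi(E)$. Applying (1) to $E'$ we get $h^0(E)=h^0(E')<\chi(E)$, which is absurd.

For (3), the direct image of $L$ on $C$ is semistable, because its pull-back to a Galois closure of
the covering is a sum of line bundles of equal degree. It has rank at most $r$ and the same
cohomology as $L$, so Theorem \ref{main} applies.
\end{proof}

For Theorem \ref{eigen} we need one more lemma. We write $\mu_{\max}$ for the largest slope of a nonzero
subsheaf.

\begin{lemma}\label{grass}
Let $E$ be a globally generated bundle on a smooth curve $C$, with $h^0(E)>\rk E$ and stable Gieseker
point. Then there are a semistable bundle $Q$ with $\mu(Q)\leq\gamma(E)$ and $h^0(Q)>\rk Q$, a subspace
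$V\subset H^0(Q)$, and a nonconstant map $\phi$ from $C$ to a Grassmannian $\G$ of subspaces of $V$, such
that $\mu_{\max}(\phi^*T_\G)\leq\gamma(E)$.
\end{lemma}

\begin{proof}
Put $r=\rk E$ and $k=h^0(E)$. Let $Q=E/E'$ be the Harder--Narasimhan factor of smallest slope, with
rank $s$ and slope $\mu$. Then $0\leq\mu\leq\mu(E)$. Put $k'=h^0(E')$. We claim that $rk'\leq(r-s)k$.
Consider the one-parameter subgroup of $\SL(H^0(E))$ with weight $k'-k$ on $H^0(E')$ and weight $k'$ on a
complement. A nonzero wedge product of $r$ sections involves at most $r-s$ sections of $E'$, so in an
adapted basis it has weight at least $rk'-(r-s)k$. If this number were positive, the closure of the
orbit of the Gieseker point would contain zero. This proves the claim.

The image $V$ of $H^0(E)$ in $H^0(Q)$ therefore has dimension $m\geq sk/r>s$, and
\[
\mu\leq\frac{m\,\mu}{m-s}\leq\frac{k\,\mu(E)}{k-r}=\gamma(E).
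\]
Let $S$ be the kernel of $V\otimes\OO\to Q$ and let $S'$ be the first term of its Harder--Narasimhan
filtration. Then $-s\mu/(m-s)=\mu(S)\leq\mu(S')\leq0$. The bundle $Q'=(V\otimes\OO)/S'$ is an extension of
$Q$ by $S/S'$, so $\mu_{\max}(Q')\leq\mu$. The subbundle $S'$ defines a map $\phi:C\to\G$, which is not
constant because $H^0(S)=0$. We have $\phi^*T_\G=S'^*\otimes Q'$, and tensor products of semistable bundles
are semistable. Hence
\[
\mu_{\max}(\phi^*T_\G)\leq\mu+\frac{s\,\mu}{m-s}\leq\gamma(E).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigen}]
We first show that if $C$ is very general and $\phi$ is a nonconstant map from $C$ to a Grassmannian
$\G$ of dimension $n$, then
\begin{equation}\label{tangent}
\mu_{\max}(\phi^*T_\G)\geq g-1-n\sqrt{B_ng}.
\end{equation}
The deformation argument is that of Arbarello and Cornalba \cite{AC}. The idea of reading it as a
failure of generic generation is taken from Landesman and Litt \cite{LL}.

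Take a family of curves over a smooth base, with bijective Kodaira--Spencer map. The relative
schemes of maps to Grassmannians can be cut into countably many smooth varieties. By generic
smoothness, a very general point of the base is a regular value for all of them. So $\phi$ extends
along every first order deformation of $C$, which means that $H^1(T_C)\to H^1(\phi^*T_\G)$ is zero.
Dually, the nonzero sheaf map $K_C\otimes\phi^*T_\G^*\to K_C^2$ kills all global sections. Hence
$K_C\otimes\phi^*T_\G^*$ is not generically generated. The smallest slope of a quotient of this bundle is
$2g-2-\mu_{\max}(\phi^*T_\G)$, and \eqref{tangent} follows from Theorem \ref{cons}(2).

Now suppose that $\gamma(E)<(1-\eps)g$, and take $Q$ and $\phi$ as in Lemma \ref{grass}. The bundle $Q$ is a
quotient of $E$, so its rank is at most $r$. By Riemann--Roch,
\[
h^1(Q)=h^0(Q)+\rk Q\,(g-1-\mu(Q))>\eps g .
\]
Theorem \ref{main} gives $h^0(Q)\leq B_r/\eps$. Thus $n=\dim\G$ is bounded in terms of $r$ and $\eps$, and
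\eqref{tangent} yields $g-1-n\sqrt{B_ng}<(1-\eps)g$. This is impossible for large $g$.
\end{proof}

\section{Final remarks}

Theorem \ref{main} gives the order of magnitude of the number of sections in each rank. It does not
give the exact list of nonempty Brill--Noether loci. The constant is effective but very large: the
proof yields $B_r\leq\exp\exp\exp(O(r^2))$, while sums of line bundles only show that $B_r\geq r^2$.
Almost all of the loss occurs in Theorem \ref{zero}, which makes no use of the Pl\"ucker relations
satisfied by $\theta$. The true growth of $B_r$ is left open, and so is the question whether bundles whose
rank grows with $g$ can improve the Yang--Yau inequality.

\medskip

Arezzo, Ghigi and Loi also proposed to use their estimate to exclude K\"ahler--Einstein metrics on a
Fano manifold $M$ of dimension $n$. This requires a globally generated bundle $E$ with stable Gieseker
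point and
\[
\gamma(E)<c_1(M)^n/n=\mu(T_M),
\]
degrees being taken with respect to $-K_M$. The proof of Lemma \ref{grass} applies on $M$, with torsion
free sheaves in place of bundles and with $\phi$ defined outside codimension two. Since
$d\phi:T_M\to\phi^*T_\G$ is nonzero, the tangent bundle has a quotient of slope at most $\gamma(E)$. So such
a bundle $E$ can exist only if $T_M$ is not slope semistable. In that case a K\"ahler--Einstein metric is
already excluded by the Kobayashi--L\"ubke theorem.

\begin{thebibliography}{99}
\small

\bibitem{AGKS} M.~Agrawal, R.~Gurjar, A.~Korwar, N.~Saxena,
\emph{Hitting-sets for ROABP and sum of set-multilinear circuits},
SIAM J. Comput. 44 (2015); arXiv:1406.7535.

\bibitem{AC} E.~Arbarello, M.~Cornalba,
\emph{Su una congettura di Petri},
Comment. Math. Helv. 56 (1981), 1--38.

\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris,
\emph{Geometry of algebraic curves, Vol.~I}, Springer, 1985.

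\bibitem{AGL} C.~Arezzo, A.~Ghigi, A.~Loi,
\emph{Stable bundles and the first eigenvalue of the Laplacian},
J. Geom. Anal. 17 (2007), 375--386.

\bibitem{BF} B.~Bakker, G.~Farkas,
\emph{The Mercat conjecture for stable rank 2 vector bundles on generic curves},
Amer. J. Math. 140 (2018); arXiv:1511.03253.

\bibitem{BeF} A.~Bertram, B.~Feinberg,
\emph{On stable rank two bundles with canonical determinant and many sections},
in: Algebraic Geometry (Catania, 1993/Barcelona, 1994), Dekker, 1998, 259--269.

\bibitem{BGN} L.~Brambila-Paz, I.~Grzegorczyk, P.~E.~Newstead,
\emph{Geography of Brill--Noether loci for small slopes},
J. Algebraic Geom. 6 (1997), 645--669.

\bibitem{EH} D.~Eisenbud, J.~Harris,
\emph{Limit linear series: basic theory},
Invent. Math. 85 (1986), 337--371.

\bibitem{FL} S.~Feyzbakhsh, C.~Li,
\emph{Higher rank Clifford indices of curves on a K3 surface},
Selecta Math. 27 (2021); arXiv:1810.10825.

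\bibitem{GH} P.~Griffiths, J.~Harris,
\emph{On the variety of special linear systems on a general algebraic curve},
Duke Math. J. 47 (1980), 233--272.

\bibitem{GKS} R.~Gurjar, A.~Korwar, N.~Saxena,
\emph{Identity testing for constant-width, and any-order, read-once oblivious
arithmetic branching programs}, arXiv:1601.08031.

\bibitem{HL} D.~Huybrechts, M.~Lehn,
\emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{LL} A.~Landesman, D.~Litt,
\emph{Geometric local systems on very general curves and isomonodromy},
J. Amer. Math. Soc. 37 (2024), 683--729.

\bibitem{La} S.~G.~Langton,
\emph{Valuative criteria for families of vector bundles on algebraic varieties},
Ann. of Math. 101 (1975), 88--110.

\bibitem{Laz} R.~Lazarsfeld,
\emph{Brill--Noether--Petri without degenerations},
J. Differential Geom. 23 (1986), 299--307.

\bibitem{Ne} P.~E.~Newstead,
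\emph{Higher rank Brill--Noether theory and coherent systems: open questions},
arXiv:2108.08169.

\bibitem{Ni} N.~Nisan,
\emph{Lower bounds for non-commutative computation},
Proc. 23rd ACM Symposium on Theory of Computing (1991), 410--418.

\bibitem{Ra} M.~Raynaud,
\emph{Sections des fibr\'es vectoriels sur une courbe},
Bull. Soc. Math. France 110 (1982), 103--125.

\bibitem{Si} C.~T.~Simpson,
\emph{Moduli of representations of the fundamental group of a smooth projective variety I},
Publ. Math. IH\'ES 79 (1994), 47--129.

\bibitem{Te1} M.~Teixidor i Bigas,
\emph{Brill--Noether theory for stable vector bundles},
Duke Math. J. 62 (1991), 385--400.

\bibitem{Te2} M.~Teixidor i Bigas,
\emph{Petri map for rank two bundles with canonical determinant},
Compos. Math. 144 (2008), 705--720.

\bibitem{Vo} C.~Voisin,
\emph{Sur l'application de Wahl des courbes satisfaisant la condition de Brill--Noether--Petri},
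Acta Math. 168 (1992), 249--272.

\bibitem{YY} P.~C.~Yang, S.-T.~Yau,
\emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. 7 (1980), 55--63.

\end{thebibliography}

\end{document}
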